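\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cC{\mathcal C}
\def\cF{\mathcal F}

\begin{document}

\title[Joint displacement and the growth of cubical groups]
{The joint displacement of isometries\\ and the growth of cubical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How far a finite symmetric set of isometries moves a metric space can be
measured in several ways: by the translation lengths of its products, by the
growth of its orbits, or by its displacement at the best base point. We show
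that these quantities agree in an injective metric space of dimension $n$, and
that their common value is reached by a product of at most $4n^2+2n$ factors.
Hence a finitely generated group has a fixed point as soon as all these short
products have one. The proof transfers to distance matrices the mechanism behind
the ultimate rank of tropical matrices. We then consider CAT(0) cube complexes
of arbitrary finite dimension. We prove that a finitely generated group acting on
such a complex either preserves a flat or contains a free semigroup generated by
two words whose lengths are bounded in terms of the dimension. In particular, if
the action is proper, the group is virtually abelian or has uniform exponential
growth.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{{\bf Introduction}}

Injective metric spaces are those in which closed balls have a common point
whenever the triangle inequality does not forbid it. They include complete real
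trees, the spaces $\ell_\infty^n$, and finite dimensional CAT(0) cube complexes
with their $\ell_\infty$ metric, and they serve as a model of nonpositive
curvature in group theory, see e.g.\ \cite{Dress,Lang,HO}.

For trees, a lemma of Serre \cite{Serre} says that a finitely generated group has
a fixed point if its generators and their pairwise products have one. It follows
that a group acting on a tree either preserves a point or a line, or grows
exponentially at a rate independent of the generators. In higher dimension,
both statements turn into problems. Haettel and Osajda \cite{HO} conjecture that,
in finite dimensional nonpositive curvature, a finitely generated group all of
whose elements have bounded orbits has a fixed point. Breuillard and Fujiwara
\cite{BF} study when the joint displacement of a set of isometries can be
detected on short products. Kar and Sageev \cite{KS} proved uniform exponential
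growth for free actions on CAT(0) square complexes, and left open the case of
cube complexes of higher dimension.

We settle the first two problems for injective spaces, and the third one in
every dimension. Let $S=S^{-1}$ be a finite set of isometries of an injective
space $X$ of dimension at most $n$, and let $\ell$ denote the stable translation
length. Our first result is the formula (Theorem~\ref{th:main})
\[
\min_{x\in X}\ \max_{s\in S}\ d(x,sx)\;=\;
\max_{1\le m\le 4n^2+2n}\ \ \max_{s_1,\dots,s_m\in S}\ \frac{\ell(s_1\cdots s_m)}{m}\,.
\]
Neither local compactness nor discreteness is assumed, and the bound on $m$ does
not depend on the size of $S$.

The idea comes from the work of Guillon, Izhakian, Mairesse and Merlet on the
ultimate rank \cite{GIMM}. They show that the least rank in the projective
closure of the powers of a max-plus matrix equals the number of cyclic classes of
its critical graph. They also characterize the semigroups of maximal ultimate
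rank through a \emph{visualization} shared by the generators, that is, a change of
potentials after which only critical arcs reach the extremal weight. We read their
formula in the opposite direction. Each cyclic class of a critical circuit
supplies a row and a column of a non-singular submatrix, so a bound on
non-singular submatrices forces critical circuits to be short. For us the matrix
is the distance matrix of an orbit, the shared visualization is a point of least
displacement, and the bound comes from the dimension of $X$.

We then apply the formula to a group $G$ acting on a CAT(0) cube complex of
dimension $n$. If no two short words generate a free semigroup, the hyperplanes
that are translated by short words form a $G$-invariant family. The formula shows
that $G$ has bounded orbits once this family is collapsed, and it follows that $G$
preserves a flat (Theorem~\ref{th:cube}). For proper actions we obtain that $G$ is
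virtually abelian or has growth rate at least a constant $c(n)>1$, for every
finite generating set (Corollary~\ref{co:ueg}).

Along the way, we find that a finite dimensional injective space has no parabolic
isometries (Corollary~\ref{co:semisimple}).

\section{{\bf Preliminaries}}\label{se:prelim}

Throughout, $n\ge1$ is an integer, isometries are bijective, and $B(x,r)$ is the
closed ball with center $x$ and radius $r$. We write $\ell_\infty^n$ for $\R^n$
with the supremum norm.

\begin{definition}
A non-empty metric space $(X,d)$ is {\em injective} if every family of balls
$B(x_i,r_i)$ satisfying $d(x_i,x_j)\le r_i+r_j$ for all $i,j$ has a common point.
It has {\em dimension at most $n$} if no non-empty open subset of
$\ell_\infty^{n+1}$ embeds isometrically in $X$.
\end{definition}

The last condition holds whenever the covering dimension of $X$ is at most $n$.
For its relation with the combinatorial dimension of Dress, see \cite{Dress,DL}.
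Every metric space lies in a smallest injective space, its {\em injective hull},
and its isometry group acts on the hull \cite{Dress,Lang}.

Let $S$ be a finite non-empty subset of a group, which is {\em symmetric}, that
is, $S=S^{-1}$. A {\em word} is a finite sequence $w=s_1\cdots s_m$ of elements
of $S$. Its {\em length} is $|w|=m$, and we also write $w$ for the product of its
letters.

\medskip

Let now $X$ be a CAT(0) cube complex of dimension at most $n$, not necessarily
locally finite. A {\em hyperplane} of $X$ is identified with the partition
$\{U,U^*\}$ of the vertex set that it defines. The non-empty sets $U$ and $U^*$ are
its {\em sides}, or {\em halfspaces}. Two hyperplanes, or two halfspaces $U,V$, are
{\em transverse} if the four sets $U\cap V$, $U\cap V^*$, $U^*\cap V$,
$U^*\cap V^*$ are non-empty. We use the following known facts.

\begin{description}
\item[(X1)] Two vertices are separated by finitely many hyperplanes, and their
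number is the distance in the $1$-skeleton \cite{Sageev}.
\item[(X2)] A family of pairwise transverse hyperplanes has at most $n$ members
\cite{Sageev}.
\item[(X3)] Let a group $G$ act on $X$, and let $\cK$ be a $G$-invariant set of
hyperplanes. There are a CAT(0) cube complex $X_{\cK}$ of dimension at most $n$
with an action of $G$, and an equivariant map on vertices $X\to X_{\cK}$, such that
the distance between the images of two vertices in the $1$-skeleton is the number
of members of $\cK$ separating them \cite[\S2.3]{CS}.
\item[(X4)] The path metric for which each cube is a unit cube of $\ell_\infty$
makes $X$ injective \cite{Bow,Miesch}. It is invariant under automorphisms, and
bi-Lipschitz equivalent to the $\ell_1$ metric and to the CAT(0) metric.
\end{description}

The injective space in (X4) has dimension at most $n$. Indeed, suppose that an
open subset of $\R^{n+1}$ embeds in $X$, and take an open cube of largest dimension
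among those meeting the image. Near a point of this cube, the image is contained
in the cube. This contradicts invariance of domain.

\section{{\bf The different displacements of a set of isometries}}

Let $S$ be a finite symmetric set of isometries of a metric space $X$. For
$x\in X$ and $m\ge0$, set
\[
D_m(x)=\max_{|w|=m} d(x,wx)\,.
\]
The sequence $(D_m(x))_m$ is subadditive, and moving $x$ changes it by a bounded
amount. So the limits below exist and do not depend on $x$.

\begin{definition}$ $
\begin{description}
\item[Translation length] For an isometry $g$, let $\ell(g)=\lim_m d(x,g^mx)/m$.
\item[Periodic displacement] For $k\ge1$, let
$\lambda_k(S)=\max_{1\le |w|\le k}\ell(w)/|w|$.
\item[Joint displacement] Let $\lambda(S)=\lim_m D_m(x)/m=\inf_{m\ge1} D_m(x)/m$.
\item[Minimal displacement] Let $\delta(S)=\inf_{x\in X}D_1(x)$.
\end{description}
\end{definition}

The joint displacement is the metric counterpart of the joint spectral radius,
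see \cite{BF}. The definitions give
\begin{equation}\label{eq:chain}
\lambda_1(S)\le\lambda_2(S)\le\cdots\le\lambda(S)\le\delta(S)\,.
\end{equation}
In general these inequalities cannot be reversed, even for a Euclidean space.

\begin{example}
The following construction is classical, see \cite{BF}. Let $a,b$ be affine
isometries of $\mathbb C^2$ with distinct fixed points, whose linear parts freely
generate a free subgroup of $SU(2)$. No non-trivial element of $SU(2)$ has the
eigenvalue $1$, so each element of $\langle a,b\rangle$ has a fixed point. For
$S=\{a^{\pm1},b^{\pm1}\}$ we get $\lambda_k(S)=0$ for all $k$, whereas
$\delta(S)>0$.
\end{example}

\section{{\bf Visualization and dimension}}

A real square matrix $A$ is {\em tropically non-singular} if a single permutation
$\sigma$ maximizes $\sum_iA_{i\sigma(i)}$. This is certified by potentials
$u_i,v_j$ such that $A_{ij}\le u_i+v_j$, with equality exactly when $j=\sigma(i)$.
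Such certificates play the part of the strict visualizations of \cite{GIMM}. They
are parametrized by an open set, the fundamental cell, on which the max-plus linear
map defined by $A$ is an isometry.

When $A$ is a distance matrix, potentials are radii of balls, and injectivity
allows us to place a piece of the cell inside the space. The next lemma does this
starting from a triangular pattern of equalities. It is the only place where the
dimension of an injective space is used.

\begin{lemma}\label{le:triangle}
Let $X$ be injective of dimension at most $n$. Consider points
$a_1,\dots,a_p$, $b_1,\dots,b_p$ of $X$ and real numbers $\alpha_i,\beta_i$ such
that, for all $i,j$:
\begin{enumerate}
\item[(a)] $d(a_i,b_j)\le\alpha_i+\beta_j$, with equality if $i=j$ and with strict
inequality if $i<j$;
\item[(b)] $d(a_i,a_j)<\alpha_i+\alpha_j$;
\item[(c)] $d(b_i,b_j)\le\beta_i+\beta_j$.
\end{enumerate}
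Then $p\le n$.
\end{lemma}

\begin{proof}
Consider the non-empty open set
$T=\{t\in\ell_\infty^p \mid \varepsilon>t_1>\cdots>t_p>0\}$. For $t\in T$, give
$a_i$ the radius $\alpha_i-t_i$ and $b_j$ the radius $\beta_j+t_j$. We claim that,
for $\varepsilon$ small, the distance between any two of these $2p$ centers is at
most the sum of their radii. For $(a_i,b_j)$ with $i\ge j$, and for $(b_i,b_j)$,
the sum has not decreased. For the other pairs the original inequality is strict.
This proves the claim.

By Zorn's lemma, there is a $1$-Lipschitz map $\varphi$ from a subset of $T$ to
$X$ which is maximal subject to
\begin{equation}\label{eq:cell}
d(\varphi(t),a_i)\le\alpha_i-t_i,\qquad d(\varphi(t),b_i)\le\beta_i+t_i
\qquad(1\le i\le p)\,.
\end{equation}
Its domain is all of $T$. Indeed, given $t\in T$, consider the $2p$ balls above
together with the balls $B(\varphi(t'),\|t-t'\|)$, for $t'$ in the domain. They
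satisfy the hypothesis in the definition of injectivity, by the claim and by
\eqref{eq:cell} for $t'$. Any common point can serve as $\varphi(t)$.

The two right-hand sides in \eqref{eq:cell} add up to $d(a_i,b_i)$, so both
inequalities are equalities. Hence $d(\varphi(t),\varphi(t'))\ge|t_i-t'_i|$ for all
$i$, and $\varphi$ is an isometric embedding. Therefore $p\le n$.
\end{proof}

The strictness in (b) matters, because the dimension does not bound the size of
all non-singular submatrices.

\begin{example}
Take edges $oa_1,\dots,oa_p,ob_1,\dots,ob_p$ at a vertex $o$, and attach a square
along $oa_i$ and $ob_j$ whenever $i\ne j$. With the $\ell_\infty$ metric, this
CAT(0) complex is injective of dimension $2$. The matrix $(d(a_i,b_j))$ has entries
$2$ on the diagonal and $1$ elsewhere, so it is non-singular of size $p$.
\end{example}

\section{{\bf The joint displacement in an injective space}}\label{se:inj}

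\subsection{Statements}

Set $k(n)=4n^2+2n$.

\begin{theorem}\label{th:main}
Let $X$ be an injective metric space of dimension at most $n$, and let $S$ be a
finite symmetric set of isometries of $X$. Then
\begin{equation}\label{eq:formula}
\lambda_{k(n)}(S)=\lambda(S)=\delta(S)\,.
\end{equation}
Moreover, for every $x\in X$ there exists $y\in X$ such that
\[
D_1(y)=\lambda(S)\qquad\text{and}\qquad d(x,y)\le n\,\bigl(D_1(x)-\lambda(S)\bigr)\,.
\]
\end{theorem}

For trees, \eqref{eq:formula} holds with $2$ in place of $k(n)$. Breuillard and
Fujiwara \cite{BF} prove this, as well as approximate versions for Gromov
hyperbolic spaces and symmetric spaces, modeled on the theorems of Berger--Wang
and Bochi for matrices. An exact formula for matrices over an ultrametric field is
given in \cite{Breu}. We know of no earlier result of this kind for injective
spaces of higher dimension.

The proof is in \S\ref{sse:proofmain}. We first draw three consequences.

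\begin{corollary}\label{co:fix}
Let a group $G$, generated by a finite symmetric set $S$, act by isometries on an
injective space of dimension at most $n$. If $\ell(w)=0$ for every word of length
at most $k(n)$, then $G$ has a fixed point. In particular, $G$ has a fixed point
if each of its elements has bounded orbits, for instance if $G$ is a torsion group.
\end{corollary}

\begin{proof}
We have $\lambda(S)=0$ by \eqref{eq:formula}, so there is a point $y$ with
$D_1(y)=0$.
\end{proof}

The same hypothesis gives bounded orbits in any metric space whose injective hull
has dimension at most $n$: apply the corollary to the hull.

The last assertion of Corollary~\ref{co:fix} is the conjecture of Haettel and
Osajda for injective spaces. The closest earlier result is their theorem for finite
dimensional Helly complexes \cite{HO}, which are discrete counterparts of injective
spaces. The assertion was also known for finite dimensional CAT(0) cube complexes,
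by an argument of Sageev \cite{Sageev}, and for median spaces of finite rank
\cite{Fio}. For CAT(0) complexes of dimension two, see \cite{NOP}.
Corollary~\ref{co:fix} needs no cell structure, and it only examines words whose
length is bounded in terms of the dimension.

\begin{corollary}\label{co:semisimple}
If $g$ is an isometry of a finite dimensional injective space, there is a point
$y$ with $d(y,gy)=\ell(g)$.
\end{corollary}

\begin{proof}
For $S=\{g,g^{-1}\}$, each word $w$ equals some $g^j$ with $|j|\le|w|$. Hence
$\lambda_k(S)=\ell(g)$ for all $k$, and Theorem~\ref{th:main} applies.
\end{proof}

\begin{corollary}\label{co:short}
Let a group $G$, generated by a finite symmetric set $S$, act on a CAT(0) cube
complex of dimension at most $n$. If every word of length at most $k(n)$ has
bounded orbits, then $G$ has a fixed point.
\end{corollary}

\begin{proof}
Combine (X4) and Corollary~\ref{co:fix}.
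\end{proof}

Gupta, Jankiewicz and Ng \cite{GJN} obtained a uniform bound of this type in
dimensions two and three.

\subsection{Proof of Theorem~\ref{th:main}}\label{sse:proofmain}

Write $\lambda=\lambda(S)$. We bound the transient part of the orbits, deduce
that a point of least displacement exists, and then find a short critical circuit
at that point.

\begin{lemma}\label{le:transient}
For all $x\in X$ and $m\ge0$,
\[
D_m(x)-m\lambda\le\max_{0\le j\le 2n}\bigl(D_j(x)-j\lambda\bigr)\,.
\]
\end{lemma}

\begin{proof}
Fix $\mu>\lambda$. The quantity $d(x,wx)-\mu|w|$ tends to $-\infty$ with $|w|$, so
it has a maximum $2\rho$ over all words. Let $w=s_1\cdots s_m$ be a shortest word
reaching this maximum. Thus every word $u$ satisfies
\begin{equation}\label{eq:max}
d(x,ux)\le2\rho+\mu|u|,\qquad\text{with strict inequality if }|u|<m\,.
\end{equation}
It is enough to prove that $m\le 2n$, and then to let $\mu$ decrease to $\lambda$.

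For each integer $i$ with $0\le 2i<m$, set
\begin{align*}
a_i&=(s_1\cdots s_i)^{-1}x, & \alpha_i&=\rho+\mu i,\\
b_i&=s_{i+1}\cdots s_m\,x, & \beta_i&=\rho+\mu(m-i)\,.
\end{align*}
We have $d(a_i,b_j)=d(x,ux)$ for the word $u=s_1\cdots s_i\,s_{j+1}\cdots s_m$,
of length $m+i-j$. This word is $w$ if $i=j$, and is shorter than $w$ if $i<j$. So
\eqref{eq:max} gives condition (a) of Lemma~\ref{le:triangle}. Since $S$ is
symmetric, $d(a_i,a_j)=d(x,ux)$ for a word $u$ of length $i+j<m$, which gives (b).
Likewise $d(b_i,b_j)=d(x,ux)$ for a word $u$ of length $2m-i-j$, which gives (c).
Lemma~\ref{le:triangle} yields $\lceil m/2\rceil\le n$.
\end{proof}

The next argument adapts the proof that a group with bounded orbits in an injective
space has a fixed point \cite{Lang}. The averaging step is due to Dress
\cite{Dress}.

\begin{lemma}\label{le:point}
For every $x\in X$ there is $y\in X$ with $D_1(y)=\lambda$ and
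$d(x,y)\le n(D_1(x)-\lambda)$.
\end{lemma}

\begin{proof}
Set $\rho=n(D_1(x)-\lambda)\ge 0$. Since $D_j(x)\le jD_1(x)$,
Lemma~\ref{le:transient} gives $d(ux,vx)\le2\rho+\lambda(|u|+|v|)$ for all words
$u,v$. Therefore the function
\[
f_0(z)=\rho+\inf_w\bigl(d(z,wx)+\lambda|w|\bigr)
\]
belongs to the set $\cF$ of functions $f:X\to\R$ such that $f\le f_0$ and
\[
f(z)+f(z')\ge d(z,z'),\qquad f(sz)\le f(z)+\lambda\qquad(z,z'\in X,\ s\in S)\,.
\]
These functions are nonnegative, and the pointwise infimum of a chain in $\cF$
lies in $\cF$. Let $f$ be a minimal element, and set
$f^*(z)=\sup_{z'}(d(z,z')-f(z'))$. Then $f^*\le f$ and $f^*(z)+f(z')\ge d(z,z')$.
As $S$ is symmetric, we have $f(sz')\ge f(z')-\lambda$, whence
$f^*(sz)\le f^*(z)+\lambda$. So $(f+f^*)/2\in\cF$, and minimality gives $f=f^*$.

By injectivity, there is $y$ with $d(y,z)\le f(z)$ for all $z$. Then
\[
f(z)=f^*(z)\le\sup_{z'}\bigl(d(z,z')-d(y,z')\bigr)\le d(y,z)\,,
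\]
so that $f=d(y,\cdot)$. We obtain $d(y,sy)=f(sy)\le\lambda$ for $s\in S$, and
$d(x,y)\le f_0(x)\le\rho$. Finally, $D_1(y)\ge\lambda$ by \eqref{eq:chain}.
\end{proof}

It remains to prove that $\lambda_{k(n)}(S)\ge\lambda$, and we may assume that
$\lambda>0$. Fix $y$ with $D_1(y)=\lambda$. Every word satisfies
$d(y,wy)\le\lambda|w|$; we call it {\em critical} if equality holds. By the
triangle inequality, the factors of a critical word are critical. Since
$D_m(y)\ge m\lambda$, there are critical words of every length.

\begin{lemma}\label{le:alphabet}
There is a symmetric subset $S'\subset S$ with at most $4n+2$ elements such that
$\lambda(S')=\lambda$.
\end{lemma}

\begin{proof}
Let $S'$ consist of the letters of a critical word of length $2n+1$ and of their
inverses. Set $\lambda'=\lambda(S')\le\lambda$. Lemma~\ref{le:transient}, applied
to $S'$ at the point $y$, gives $(2n+1)(\lambda-\lambda')\le2n(\lambda-\lambda')$.
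Hence $\lambda'=\lambda$.
\end{proof}

We replace $S$ by $S'$, keeping the same point $y$, and we order $S$ linearly. An
infinite word is called {\em critical} if all its prefixes are. The infinite
critical words form a closed subset of $S^{\mathbb N}$, which is non-empty by
K\"onig's lemma. Let $\omega=s_1s_2\cdots$ be its lexicographically least element.
For $i\ge0$, write $w_i=s_1\cdots s_i$ for the prefixes of $\omega$ and
$\omega_i=s_{i+1}s_{i+2}\cdots$ for its tails. The use of a least word is borrowed
from the theory of nilpotent matrix algebras, see \cite{Ufn}.

\begin{lemma}\label{le:tails}
At most $n$ distinct tails of $\omega$ begin with a given letter.
\end{lemma}

\begin{proof}
Let $\omega_{i_1}<\cdots<\omega_{i_p}$ be tails with the same first letter. For
$q<r$, the infinite word $w_{i_r}\omega_{i_q}$ is smaller than
$w_{i_r}\omega_{i_r}=\omega$, so it is not critical. Choose $M\ge1$ so large that,
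denoting by $v_q$ the prefix of length $M$ of $\omega_{i_q}$, no word $w_{i_r}v_q$
with $q<r$ is critical. Set
\[
a_q=v_q\,y,\qquad \alpha_q=\lambda M,\qquad b_q=w_{i_q}^{-1}y,\qquad
\beta_q=\lambda\, i_q\,.
\]
We have $d(a_q,b_r)=d(y,w_{i_r}v_q\,y)$, and $w_{i_q}v_q$ is a prefix of $\omega$.
This gives condition (a) of Lemma~\ref{le:triangle}. The words $v_q$ share their
first letter, so $d(a_q,a_r)\le2\lambda(M-1)$, which gives (b). Condition (c)
follows from $d(y,b_q)\le\beta_q$. Hence $p\le n$.
\end{proof}

So $\omega$ has at most $n(4n+2)=k(n)$ distinct tails, and $\omega_i=\omega_j$ for
some $0\le i<j\le k(n)$. All the powers of $w=s_{i+1}\cdots s_j$ are factors of
$\omega$, hence critical. Thus $\ell(w)=\lambda|w|$ with $|w|\le k(n)$. Together
with \eqref{eq:chain} and Lemma~\ref{le:point}, this proves
Theorem~\ref{th:main}. \qed

\subsection{Examples}

The length $k(n)$ has to grow with $n$, and the dimension has to be finite.

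\begin{example}\label{ex:coxeter}
On $\ell_\infty^n$, let $s_0$ change $x_1$ into $-x_1$, let $s_n$ change $x_n$ into
$2-x_n$, and let $s_i$ exchange $x_i$ and $x_{i+1}$ for $0<i<n$. These $n+1$
involutions have no common fixed point. All of them except $s_i$ fix the point
whose first $i$ coordinates are $0$ and whose other coordinates are $1$. So every
word of length at most $n$ has a fixed point, and $k(n)$ cannot be replaced by $n$.
The same holds in Corollary~\ref{co:short}, since the $s_i$ preserve the standard
cubulation of $\R^n$.
\end{example}

\begin{example}
A finitely generated infinite torsion group acts with unbounded orbits on the
injective hull of its Cayley graph. By Corollary~\ref{co:fix}, this hull is infinite
dimensional.
\end{example}

\section{{\bf The growth of a group acting on a cube complex}}

\subsection{Statements}

A {\em flat} of a CAT(0) space is a convex subset isometric to a Euclidean space,
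possibly a point. We say that two group elements form a {\em free pair} if they
freely generate a free semigroup of rank two.

\begin{theorem}\label{th:cube}
For each $n\ge1$ there is an integer $L(n)$ with the following property. Let a
group $G$, generated by a finite symmetric set $S$, act by automorphisms on a
CAT(0) cube complex $X$ of dimension at most $n$. Then at least one of the
following holds.
\begin{description}
\item[(A)] Two words of length at most $L(n)$ form a free pair.
\item[(B)] There are normal subgroups $K\subset G_0$ of $G$ such that $K$ fixes a
point of $X$, the quotient $G_0/K$ is free abelian of rank at most $n$, and
$[G:G_0]\le2^nn!$. Moreover, $G$ preserves a flat of $X$.
\end{description}
\end{theorem}

In dimension two, the alternative between a short free pair and an invariant
Euclidean subspace is due to Kar and Sageev \cite{KS} for hyperbolic generators,
and to Gupta, Jankiewicz and Ng \cite{GJN} for arbitrary ones. In higher dimension,
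uniform exponential growth was known under additional assumptions: for free actions
on suitable complexes with isolated flats \cite{GJN}, and for virtually
torsion-free hierarchically hyperbolic groups \cite{ANS}, which cover many cubical
groups. To our knowledge the general case is new, already for free actions in
dimension three.

The {\em growth rate} of $(G,S)$ is $\lim_m|B_m|^{1/m}$, where $B_m$ is the set of
elements represented by words of length at most $m$.

\begin{corollary}\label{co:ueg}
Let a finitely generated group $G$ act with finite vertex stabilizers on a CAT(0)
cube complex of dimension at most $n$. Either $G$ is virtually abelian, or its
growth rate is at least $2^{1/L(n)}$ for every finite symmetric generating set.
\end{corollary}

\begin{proof}
In case (A) we have $|B_{mL(n)}|\ge2^m$. In case (B), the group $K$ preserves a
cube, so a subgroup of finite index in $K$ fixes a vertex, and $K$ is finite. Then
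$G_0$ is finitely generated and finite-by-abelian, hence virtually abelian.
\end{proof}

\subsection{Proof of Theorem~\ref{th:cube}}

Let $R\ge n+1$ be a Ramsey number: every coloring of the pairs of an $R$-element set
with three colors has $n+1$ elements all of whose pairs get the first color, or a
monochromatic triangle of another color. Set
\[
N=R!\,,\qquad k=k(n)\,,\qquad L(n)=6N^2(k+2n+2)\,.
\]
Free pairs will come from the usual ping-pong criterion: if $c_1V$ and $c_2V$ are
disjoint subsets of a non-empty set $V$, then $c_1,c_2$ form a free pair.

An element $g$ {\em skewers} the hyperplane $\{U,U^*\}$, or either of its sides, if
$g^jU\subsetneq U$ for some integer $j\ne0$. Let $\cH(g)$ be the set of hyperplanes
skewered by $g$, so that $\cH(hgh^{-1})=h\cH(g)$. The first lemma gathers standard
facts, compare \cite{CS}.

\begin{lemma}\label{le:skewer}
Let $g\in G$ and let $x$ be a vertex.
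\begin{enumerate}
\item If $gU\subsetneq U$, then $x\in g^iU$ for $i\ll0$ and $x\notin g^iU$ for
$i\gg0$.
\item A hyperplane is in $\cH(g)$ if and only if it has a side $U$, called
{\em forward}, with $g^ix\in U$ for $i\gg0$ and $g^ix\notin U$ for $i\ll0$. The
forward side satisfies $g^{n!}U\subsetneq U$. The set $\cH(g)$ is a finite union of
$\langle g\rangle$-orbits.
\item A hyperplane fixed by a non-zero power of $g$ is transverse to every member of
$\cH(g)$.
\item If $\cK$ is a $g$-invariant set of hyperplanes disjoint from $\cH(g)$, the
number of members of $\cK$ separating $x$ from $g^mx$ is bounded independently
of $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). A vertex of $U\setminus gU$ has this property, and only finitely many
hyperplanes separate it from $x$.

(2). A skewered hyperplane has a side $U$ with $g^jU\subsetneq U$ and $j>0$.
Applying (1) to $g^j$ and to the vertices $x,gx,\dots,g^{j-1}x$ shows that $U$ is
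forward. Conversely, let $U$ be forward. By (X2), $U$ and $g^jU$ are not transverse
for some $1\le j\le n$. Both contain $g^ix$ for $i\gg0$ and neither does for
$i\ll0$, so one contains the other. The inclusion $g^{-j}U\subset U$ would put
$g^ix$ in $U$ for arbitrarily negative $i$. Hence $g^jU\subsetneq U$, and
$g^{n!}U\subsetneq U$. Finally, each member of $\cH(g)$ has a translate separating
$x$ from $gx$.

(3). Otherwise, a side $U$ of the fixed hyperplane is contained in a side $V$ of a
skewered one. Some power $c$ of $g$ satisfies $cU=U$ and $cV\subsetneq V$. Then
$U\subset\bigcap_i c^iV$, which is empty by (1).

(4). Every hyperplane to be counted lies in the $\langle g\rangle$-orbit of one of
the finitely many $h\in\cK$ separating $x$ from $gx$. Finite orbits contribute a
bounded amount. If the orbit of $h$ is infinite, then $h$ separates $g^ix$ from
$g^{i+1}x$ for only finitely many $i$. By (2), as $h\notin\cH(g)$, the vertices
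$g^ix$ then lie on the same side of $h$, except for a finite number $e$ of indices.
If $g^jh$ separates $x$ from $g^mx$, then $-j$ or $m-j$ is one of these indices.
This leaves at most $2e$ values of $j$.
\end{proof}

The first half of the next lemma is the ``all or nothing'' principle of Kar and
Sageev \cite{KS}. Jankiewicz \cite{Jan} extended it to all dimensions, and also
obtained an alternative in which bounded powers stabilize a hyperplane. We prove the
form that we need.

\begin{lemma}\label{le:chain}
Let $a,b\in G$, let $U$ be a halfspace with $aU\subsetneq U$, and set $U_i=a^iU$.
Assume that no two words of length at most $2N$ in $a^{\pm1},b^{\pm1}$ form a free
pair. Then either $b$ skewers all the $U_i$, or $b$ skewers none of them and
$b^NU_i=U_i$ for some $i$.
\end{lemma}

\begin{proof}
Suppose first that $b$ skewers some of the $U_i$ but not all. After possibly
replacing $a$ by $a^{-1}$ and $U$ by $U^*$, there is $i$ such that $b$ skewers
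$U_i$ but not $V=U_{i+1}$. Choose $c=b^{\pm n!}$ with $cU_i\subsetneq U_i$. By (X2),
$V$ and $c^jV$ are not transverse for some $1\le j\le n$. Both lie in $U_i$, so
their complements meet. They are not strictly nested, because $V$ is not skewered,
and they are not equal, by Lemma~\ref{le:skewer}-(3). So they are disjoint. Now $a$
and $c^ja$ map $U_i$ onto its disjoint subsets $V$ and $c^jV$. This is a free pair
of length at most $n\cdot n!+1\le N$, a contradiction.

Suppose next that $b$ skewers no $U_i$ and that $b^N$ fixes no $U_i$. For a given
$i$, no two of the $R$ halfspaces $b^mU_i$, $0\le m<R$, are equal or nested. So any
two of them are transverse, or disjoint, or have disjoint complements. By (X2) and
the choice of $R$, three of them are pairwise disjoint (type I), or three of them
have pairwise disjoint complements (type II).

By Lemma~\ref{le:skewer}-(1), a given vertex lies in all these $R$ halfspaces when
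$i\ll0$, and in none of them when $i\gg0$. Hence there is a least index $i$ of type
I, and $i-1$ is of type II. Set $V=U_{i-1}^*$ and $W=U_i$. There are exponents
$0<r<R$ and $0<p<q<R$ such that $b^rV\subset V^*$, and such that $W,b^pW,b^qW$ are
pairwise disjoint. For $m\in\{p,q\}$, the element $c_m=a^{-1}b^mab^r$ satisfies
\[
c_mV\subset a^{-1}b^maV^*=a^{-1}b^mW\subset a^{-1}W^*=V\,.
\]
The sets $a^{-1}b^pW$ and $a^{-1}b^qW$ are disjoint. So $c_p,c_q$ form a free pair
of length at most $2R\le2N$, again a contradiction.
\end{proof}

\begin{lemma}\label{le:transverse}
Let $a,b\in G$, and assume that no two words of length at most $6N^2$ in
$a^{\pm1},b^{\pm1}$ form a free pair. Then every hyperplane of
$\cH(a)\setminus\cH(b)$ is transverse to every hyperplane of $\cH(b)$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{le:chain} only to elements of length at most $2N+1$ in
$a^{\pm1},b^{\pm1}$. This is allowed because $2N(2N+1)\le6N^2$.

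We first show that $a^N\cH(b)=\cH(b)$. Let $b$ skewer $V$, and let
$\varepsilon=\pm1$. We must prove that $b$ skewers $a^{\varepsilon N}V$. If $a$
skewers $V$, the halfspaces $a^{Ni}V$ form a chain, and Lemma~\ref{le:chain} shows
that $b$ skewers all of them. If $a$ does not skewer $V$, consider the chain
$V_i=b^{Ni}V$. By Lemma~\ref{le:chain}, $a^NV_i=V_i$ for some $i$. Since $b$ skewers
$V_i$, so does its conjugate $b'=a^{-\varepsilon N}ba^{\varepsilon N}$. By
Lemma~\ref{le:chain} again, $b'$ skewers $V_0=V$. This means that $b$ skewers
$a^{\varepsilon N}V$.

Now let $U$ be skewered by $a$ but not by $b$. Lemma~\ref{le:chain}, applied to the
chain $a^{Ni}U$, gives an index $i$ such that $b^N$ fixes $a^{Ni}U$. By
Lemma~\ref{le:skewer}-(3), this halfspace is transverse to all of $\cH(b)$. Hence
$U$ is transverse to all of $a^{-Ni}\cH(b)=\cH(b)$.
\end{proof}

From now on we assume that (A) fails, and we prove (B). Lemma~\ref{le:transverse}
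applies to any two words of length at most $k+2n+2$. Fix a vertex $x$.

\medskip

\emph{Step 1: an invariant family of hyperplanes.}
Let $\cH_m$ be the union of the sets $\cH(w)$ for $|w|\le m$. Suppose that the
$n+1$ inclusions $\cH_{k+2j}\subset\cH_{k+2j+2}$, $0\le j\le n$, are all strict.
Choose $h_j\in\cH_{k+2j+2}\setminus\cH_{k+2j}$, skewered by a word $g_j$ of length
at most $k+2j+2$. For $i<j$ we have $h_j\in\cH(g_j)\setminus\cH(g_i)$, so $h_j$ is
transverse to $h_i$. This contradicts (X2).

Hence $\cH_m=\cH_{m+2}$ for some $m$ with $k\le m\le k+2n$. We denote this set by
$\cH$. Since $s\cH_m\subset\cH_{m+2}$ for all $s\in S$, it is $G$-invariant.

\medskip

\emph{Step 2: the other hyperplanes.}
Let $\cK$ be the complement of $\cH$. No word of length at most $k$ skewers a member
of $\cK$. By Lemma~\ref{le:skewer}-(4), each such word has bounded orbits in the
complex $X_{\cK}$ of (X3). By Corollary~\ref{co:short}, $G$ has a fixed point in
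$X_{\cK}$. Consequently,
\begin{equation}\label{eq:bounded}
\sup_{g\in G}\ \#\{h\in\cK\mid h\text{ separates $x$ from $gx$}\}<\infty\,.
\end{equation}

\medskip

\emph{Step 3: the subgroups $G_0$ and $K$.}
Call two members of $\cH$ {\em adjacent} if they are distinct and not transverse.
By (X2), the resulting graph has at most $n$ connected components. Let $\cC$ be one
of them, and let $a_{\cC}$ be a word of length at most $m$ skewering a member of
$\cC$. By Lemma~\ref{le:transverse} and connectedness, $a_{\cC}$ skewers all of
$\cC$. Call its forward sides the {\em positive} halfspaces of $\cC$. By
Lemma~\ref{le:skewer}-(2), the positive sides of adjacent hyperplanes are nested.

Given a side of a hyperplane, exactly one side of an adjacent hyperplane is nested
with it. So the last property determines the positive sides of $\cC$, up to
reversing all of them. Therefore $G$ acts by signed permutations on the set of
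components. Let $G_0$ be the kernel of this action. Its index is at most $2^nn!$.

For vertices $z,z'$, let $\beta_{\cC}(z,z')$ be the number of positive halfspaces of
$\cC$ containing $z'$ but not $z$, minus the number of those containing $z$ but not
$z'$. This function is $G_0$-invariant and satisfies
$\beta_{\cC}(z,z'')=\beta_{\cC}(z,z')+\beta_{\cC}(z',z'')$. So
$\tau_{\cC}(g)=\beta_{\cC}(z,gz)$ does not depend on $z$, and defines a homomorphism
$G_0\to\Z$. Let $K$ be the intersection of the kernels of the $\tau_{\cC}$.
Conjugation by $G$ permutes these homomorphisms up to sign, so $K$ is normal in $G$.
The quotient $G_0/K$ embeds in $\Z^n$.

\medskip

\emph{Step 4: the group $K$ has a fixed point.}
We first claim that the $K$-orbit of a positive halfspace $U$ of $\cC$ is finite.
Otherwise, by (X2), two distinct members of the orbit are not transverse. They are
positive, hence nested, and we get $g\in K$ with $gU\subsetneq U$.

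Let $V,V'$ be the positive sides of adjacent members of $\cC$, with $V$ forward for
$g$. For some $1\le j\le n$, the positive halfspaces $V'$ and $g^jV'$ are not
transverse, so they are equal or strictly nested. Equality is excluded by
Lemma~\ref{le:skewer}-(3), so $g$ skewers $V'$. As $V'$ is nested with $V$, it is
the forward side of its hyperplane, by Lemma~\ref{le:skewer}-(2). By connectedness,
every positive $V$ in $\cC$ is forward for $g$, and satisfies $g^{n!}V\subset V$.
Take a vertex $z\notin U$ and a large multiple $e$ of $n!$. Then $g^ez\in U$, and
every positive halfspace of $\cC$ containing $z$ also contains $g^ez$. Thus
$\tau_{\cC}(g^e)>0$, which contradicts $g\in K$. The claim is proved.

Say that a positive halfspace $V$ of $\cC$ is {\em split} if $x$ lies in some
members of its $K$-orbit but not in all. If $V$ separates $x$ from $gx$ with
$g\in K$, then $V$ is split. Let $a\in G_0$ be a positive power of $a_{\cC}$. By
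Lemma~\ref{le:skewer}-(2), the positive halfspaces of $\cC$ fall into finitely many
$\langle a\rangle$-orbits. For each representative $V$, the $K$-orbit of $a^iV$ is
the image under $a^i$ of the finite $K$-orbit of $V$, whose members are all forward
for $a$. So $a^iV$ is not split when $|i|$ is large, and only finitely many
halfspaces are split.

Together with \eqref{eq:bounded} and (X1), this shows that the orbit $Kx$ is
bounded. Hence $K$ fixes its circumcenter for the CAT(0) metric.

\medskip

\emph{Step 5: the flat.}
The fixed point set of $K$ is closed, convex and $G$-invariant for the CAT(0)
metric. The finitely generated, virtually abelian group $G/K$ acts on it. The action
is proper, because $|\tau_{\cC}(g)|$ is at most the distance from $x$ to $gx$ in the
$1$-skeleton. It is by semisimple isometries, because all automorphisms of $X$ are
semisimple \cite{Bri}, and semisimplicity passes to invariant closed convex subsets
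\cite[II.6.2]{BH}. By the flat torus theorem \cite[II.7.2]{BH}, a finitely
generated, virtually abelian group acting properly by semisimple isometries on a
complete CAT(0) space preserves a flat. This proves (B), and
Theorem~\ref{th:cube}. \qed

\section{{\bf Summary and open issues}}

The table compares the results above with the earlier ones known to us.

\medskip

\begin{center}
\small
\begin{tabular}{l|l|l}
Question & Earlier & Here \\[1mm] \hline && \\[-2mm]
Short products realize $\delta(S)$ & trees \cite{BF} &
injective spaces, Thm.~\ref{th:main} \\[1mm] \hline && \\[-2mm]
Fixed point if all elements & Helly complexes \cite{HO}, &
injective spaces, Cor.~\ref{co:fix} \\
have bounded orbits & median spaces \cite{Fio} & \\[1mm] \hline && \\[-2mm]
Short words detect a fixed & dimension $\le3$ \cite{GJN} &
all dimensions, Cor.~\ref{co:short} \\
point in a cube complex & & \\[1mm] \hline && \\[-2mm]
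Short free pair or invariant & dimension $2$ \cite{KS,GJN} &
all dimensions, Thm.~\ref{th:cube} \\
flat in a cube complex & & \\[1mm]
\end{tabular}
\end{center}

\medskip

All the spaces in the last column are finite dimensional. Our arguments do not
address the conjecture of \cite{HO} for general CAT(0) spaces or complexes, and we
made no attempt to optimize $L(n)$. By Example~\ref{ex:coxeter}, the best length in
Theorem~\ref{th:main} lies between $n+1$ and $4n^2+2n$.

\begin{problem}
Does \eqref{eq:formula} hold with a length that is linear in $n$?
\end{problem}

The fixed point theorem is valid in every finite dimensional injective space, but
the ping-pong arguments depend on halfspaces.

\begin{problem}
Let a finitely generated group act properly on a finite dimensional injective space.
Is it either virtually abelian or of uniform exponential growth?
\end{problem}

\end{document}
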